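\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\DD{\mathbb D}
\def\Flb{\overline{\mathbb F}_\ell}\def\Zlb{\overline{\mathbb Z}_\ell}\def\Qlb{\overline{\mathbb Q}_\ell}
\def\Bun{\mathrm{Bun}}\def\Par{\mathrm{Par}}\def\Perf{\mathrm{Perf}}\def\Rep{\mathrm{Rep}}
\def\IndPerf{\mathrm{IndPerf}}\def\IndCoh{\mathrm{IndCoh}}\def\Coh{\mathrm{Coh}}
\def\Hom{\mathrm{Hom}}\def\Hck{\mathrm{Hck}}\def\Div{\mathrm{Div}}\def\Spd{\mathrm{Spd}}
\def\nilp{\mathrm{nilp}}\def\de{\mathrm{de}}\def\pr{\mathrm{pr}}
\def\cD{\mathcal D}\def\cO{\mathcal O}\def\cN{\mathcal N}\def\cX{\mathcal X}\def\cY{\mathcal Y}
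\def\cU{\mathcal U}\def\cW{\mathcal W}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cR{\mathcal R}
\def\Ds{\mathcal D_{\blacksquare}}
\def\hG{\widehat G}\def\hH{\widehat H}\def\hD{\widehat D}\def\tG{\widetilde G}\def\tH{\widetilde H}
\DeclareMathOperator*{\colim}{colim}

\title{The extended spectral action at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract.} Let $G$ be a quasi-split reductive group over a non-archimedean local field of residue characteristic $p$. Dillery and Eteve extended the spectral action of Fargues and Scholze to the stack $\Bun_G^e$ of $G$-torsors on the Kaletha gerbe. With integral or modular coefficients, both constructions assume that $\ell$ does not divide $|\pi_1(\hG)_{\mathrm{tor}}|$. We construct the extended spectral action for every $\ell\neq p$, which also removes this hypothesis from the spectral action on $\Bun_G$. We then prove the reduction conjecture of Dillery and Eteve, with no assumption on the center. Finally, we reduce the categorical local Langlands conjecture and its extended version to groups with connected center. In particular, the case of $\mathrm{GL}_n$ implies that of $\mathrm{SL}_n$ and all its inner forms.

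\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

Let $F$ be a non-archimedean local field of residue characteristic $p$, let $G$ be a quasi-split connected reductive group over $F$, and let $\Lambda\in\{\Flb,\Zlb,\Qlb\}$ with $\ell\ne p$. We say that $\ell$ is \emph{good} if $\Lambda=\Qlb$ or $\ell\nmid|\pi_1(\hG)_{\mathrm{tor}}|$. For good $\ell$, Fargues and Scholze \cite[Theorem X.0.1]{FS} assemble the Hecke operators into an action of $\Perf(\Par_G)$ on $\cD(\Bun_G):=\cD_{\mathrm{lis}}(\Bun_G,\Lambda)$. Here $\Par_G=Z^1(W_F,\hG)/\hG$ is the stack of $L$-parameters.

To reach all inner forms of $G$, Fargues \cite{Far} replaces $\Bun_G$ by the stack
\[
\Bun_G^e=\bigsqcup_{\lambda\in\Hom_F(u,Z_G)}\Bun_G^{e,\lambda}
\]
of $G$-torsors on the Kaletha gerbe on which the band $u$ acts centrally. Each piece is isomorphic to $\Bun_H$ for an inner form $H$ of $G$, and every inner form occurs. On the dual side one puts $\hG^e=\varprojlim_Z\widehat{G/Z}$, with $Z$ finite central, and $\Par_G^e=Z^1(W_F,\hG)/\hG^e$. Dillery and Eteve define Hecke operators indexed by $\Rep(\hG^e)$ which move between the pieces. Their main result is the following.

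\begin{thm}[{\cite[Theorem 4.3.1]{DE}}]
If $\ell$ is good, the spectral actions on the pieces $\Bun_G^{e,\lambda}$ extend to an action of $\Perf(\Par_G^e)$ on $\cD(\Bun_G^e)$.
\end{thm}

Our main theorem removes the hypothesis on $\ell$.

\begin{thm}\label{thm:A}
For every $\ell\neq p$ there is a compactly supported action of $\Perf(\Par_G^e)$ on $\cD(\Bun_G^e)^\omega$ with the following properties.
\begin{enumerate}
\item The action of $\Perf(\Par_G)$ preserves each piece $\Bun_G^{e,\lambda}$, and there it induces the Hecke action of \cite{FS}, with its Weil group equivariance. If $\ell$ is good, it is the Fargues--Scholze spectral action.
\item $\Rep(\hG^e)$ acts by the extended Hecke operators of \cite{DE}.
\end{enumerate}
As in \cite{DE}, the action depends only on an isomorphism $C^\sharp\cong\widehat{\overline F}$.
\end{thm}

\begin{corol}
For every connected reductive group $H$ over $F$ and every $\ell\ne p$, the Hecke action on $\cD(\Bun_H)^\omega$ extends to a compactly supported action of $\Perf(\Par_H)$.
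\end{corol}

This corollary also appears to be new when $\ell$ is not good. The motivic spectral action \cite[Theorem 6.2]{Sch} inverts $|\pi_0(Z_G)|$, and the recent work \cite{Zou} assumes that $\ell$ does not divide it.

Fix a Whittaker datum $(U,\psi)$, and let $\cW$ be the extension by zero of $\text{c-ind}_{U(F)}^{G(F)}\psi$ from the open stratum of the trivial bundle. By Theorem \ref{thm:A}, the following conjectures make sense for all $\ell\neq p$.

\begin{conj}[{\cite[Conjecture X.3.5]{FS}, \cite[Conjecture 1.1.7]{DE}}]\label{conj}\leavevmode
\begin{itemize}
\item[$(\mathrm C_G)$] There is a $\Perf(\Par_G)$-linear equivalence $\cD(\Bun_G)\cong\IndCoh_{\nilp}(\Par_G)$ sending $\cW$ to $\cO$.
\item[$(\mathrm C^e_G)$] There is a $\Perf(\Par^e_G)$-linear equivalence $\cD(\Bun^e_G)\cong\IndCoh_{\nilp}(\Par^e_G)$ sending $\cW$ to $\cO$.
\end{itemize}
\end{conj}

For good $\ell$, Dillery and Eteve conjecture that the extended category is obtained from the usual one by extension of scalars \cite[Conjectures 1.1.9 and 4.5.7]{DE}. They prove this when $Z_G$ is connected and $H^1(F,Z_G)=0$. We prove it in general.

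\begin{thm}\label{thm:B}
If $\ell$ is good, the natural functor
\begin{equation}\label{eq:red}
\cD(\Bun_G)\otimes_{\IndPerf(\Par_G)}\IndPerf(\Par_G^e)\longrightarrow\cD(\Bun_G^e)
\end{equation}
is an equivalence. The same holds with $B\hG$ and $B\hG^e$ in place of $\Par_G$ and $\Par_G^e$. Moreover, $(\mathrm C_G)$ and $(\mathrm C_G^e)$ are equivalent.
\end{thm}

The reduction of $(\mathrm C_G)$ to groups with connected center is listed as open in \cite[Section 1.1]{DE}. The closest earlier result is that of Zou \cite{Zou}, which passes from a group to its quotient by a suitable central torus. Our last theorem carries out the reduction for all coefficients.

\begin{thm}\label{thm:C}
Let $\ell\neq p$ be arbitrary, let $\mathbf T$ be the abstract Cartan of $G$, and let $G'=(G\times\mathbf T)/Z_G$, a group with center $\mathbf T$. Then $(\mathrm C_{G'})$ implies $(\mathrm C_G)$ and $(\mathrm C_G^e)$.
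\end{thm}

Let $F$ be $p$-adic and $\Lambda=\Qlb$. Hansen and Mann \cite[Theorem 1.1.1]{HM} prove $(\mathrm C_{\mathrm{GL}_n})$, assuming their Conjecture 1.6.2 on compatibility with Eisenstein series.

\begin{corol}\label{cor:SL}
If $F$ is $p$-adic, $\Lambda=\Qlb$, and \cite[Conjecture 1.6.2]{HM} holds, then $(\mathrm C_{\mathrm{SL}_n})$ and $(\mathrm C^e_{\mathrm{SL}_n})$ hold.
\end{corol}

We do not prove any new case of Conjecture \ref{conj} unconditionally. When $\ell$ is not good, we show that \eqref{eq:red} is fully faithful, but we do not know whether it is essentially surjective.

\subsection{Outline of the construction}

The hypothesis on $\ell$ enters \cite{FS} through a presentation of $\Perf(\Par_G)$ with generators $\Rep(\hG)$. To avoid it we add generators, namely line bundles which act by automorphisms of $\Bun_G$. For $\mathrm{SL}_n$ these automorphisms come from conjugation by $\mathrm{GL}_n(F)$.

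We embed $G$ in a group $G'$ with connected center, so that $D=G'/G$ is a torus and every $\ell$ is good for $G'$. Trivializing the associated $D$-bundle away from a point gives a tower of \'etale covers $Y_K\to\Bun_{G'}$, with abelian Galois groups $N_K$. The Hecke operators of $G'$ lift to $Y_K$, and moving the legs changes a lift by a deck transformation. The lifted operators are therefore indexed by representations of $\hG'\times S_K$, where $S_K$ is Cartier dual to $N_K$ and the Weil group mixes the two factors. A twisted form of the Fargues--Scholze presentation then gives an action of $\Perf(\Par_{G'}/S_K)$, and this stack maps to $\Par_G$. In the limit over $K$ we obtain the spectral action on all the pieces of $\Bun_G^e$ at once.

Several ideas here come from earlier work. Kaletha \cite{Kal} uses embeddings into groups with connected center to compare rigid inner forms with isocrystals. Passage to connected center is used at the level of Bernstein centers in \cite[Corollary 6.3]{Sch}. Duality between actions of the center on the two sides appears in \cite{GR} and \cite{Zou}. The proof of Theorem \ref{thm:B} combines a categorical form of Dade's theorem on strongly graded rings \cite{Dade} with Weyl's dimension formula.

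\subsection{Notation and conventions}

\subsubsection{Fields}
We write $\Gamma$, $W_F$, $I_F$, $P_F$ for the Galois, Weil, inertia and wild inertia groups, and we fix $\sqrt q\in\Lambda$. We fix an algebraically closed perfectoid field $C$ of characteristic $p$ and an isomorphism $C^\sharp\cong\widehat{\overline F}$. This gives a point $y\in\Div^1(C)$.

\subsubsection{Sheaves}\label{sec:sheaves}
All $v$-stacks are taken over $\Spd\,C$, which does not change $\cD(\Bun_G)$ by \cite[Proposition VII.7.3]{FS}. We write $\cD\subset\Ds$ for lisse and solid sheaves of $\Lambda$-modules.

On $\Ds$, every pullback $f^*$ has a left adjoint $f_\natural$ satisfying base change and the projection formula \cite[Proposition VII.3.1]{FS}. Thus $\Ds$ is a lax symmetric monoidal functor on correspondences \cite[Section 3.3]{HeM}. Consequently, if a groupoid $H\rightrightarrows V$ acts on $V'\to V$, then $\Ds(H)$ is monoidal under convolution and acts on $\Ds(V')$; see \cite[Chapter 9]{GaR}. This structure is functorial under base change, and under $\natural$-pushforward along maps of groupoids with the same objects. Pullback and $\natural$-pushforward along $H$-equivariant maps are $\Ds(H)$-linear. This is the formalism used to define Hecke operators in \cite[Section IX.2]{FS}.

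\subsubsection{Categories}
Categories are stable, $\Lambda$-linear and idempotent complete. We put $\Rep(H)=\Perf(BH)$, and $\DD(N)=\mathrm{Spec}\,\Lambda[N]$ for an abelian group $N$. Stacks of parameters are disjoint unions of quasi-compact components. For them, $\IndPerf$ and $\IndCoh$ denote the products of the categories attached to the components, and gradings are understood component by component. An action is \emph{compactly supported} if on each compact object it factors through finitely many components.

\section{Spectral action patterns}

\subsection{De-equivariantization}

Let $N$ be an abelian group and $S=\DD(N)$, so that $\IndPerf(BS)$ is the category of $N$-graded complexes. If it acts on $\mathcal C$, we write $B\mapsto B(n)$ for the action of $n\in N$, and we put
\[
\mathcal C^{\de}=\mathcal C\otimes_{\IndPerf(BS)}\mathrm{Mod}_\Lambda=\mathrm{Mod}_{\Lambda[N]}(\mathcal C).
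\]
If $\mathcal C$ is compactly generated, then $\mathcal C^{\de}$ is generated by the free modules on compact objects. For compact $A$ we have
\begin{equation}\label{eq:de}
\Hom_{\mathcal C^{\de}}(A\otimes\Lambda[N],B\otimes\Lambda[N])=\bigoplus_{n\in N}\Hom_{\mathcal C}(A,B(n)).
\end{equation}

\begin{lem}\label{lem:de}\leavevmode
\begin{enumerate}
\item Let $\Phi:\mathcal C\to\mathcal C'$ be an $\IndPerf(BS)$-linear functor between compactly generated categories which preserves colimits and compact objects. If $\Phi^{\de}$ is an equivalence, then so is $\Phi$.
\item Let $\mathcal Z$ be the quotient of a finitely presented affine $\Lambda$-scheme by a flat affine group scheme, and let $r:\mathcal Z'\to\mathcal Z$ be an $S$-torsor. Then $r^*$ induces fully faithful functors $\IndPerf(\mathcal Z)^{\de}\to\IndPerf(\mathcal Z')$ and $\IndCoh(\mathcal Z)^{\de}\to\IndCoh(\mathcal Z')$.
\end{enumerate}
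\end{lem}

\begin{proof}
(1) The functor $\Phi^{\de}$ respects the sum in \eqref{eq:de}, so $\Phi$ is fully faithful. Any $B\in\mathcal C'$ is a retract of the object underlying $B\otimes\Lambda[N]$, and that object lies in the image of $\Phi$.

(2) We have $r_*r^*B=\bigoplus_nB(n)$. If $A$ and $B$ are perfect or coherent, then $\Hom(A,-)$ commutes with this sum, because its terms are uniformly bounded below. Now compare with \eqref{eq:de}.
\end{proof}

\subsection{A twisted presentation}

Fix a dense subgroup $W^0\subset W_F$, the preimage of a subgroup $\Z[1/p]\rtimes\Z$ of $W_F/P_F$ as in the proof of \cite[Theorem VIII.1.3]{FS}. Let $P\subset P_F$ be open and normal in $W_F$, and let $W$ be the discrete group $W^0/P$. If $\hH$ is a dual group on which $P$ acts trivially, then $Z^1(W,\hH)=Z^1(W_F/P,\hH)$. This is an affine scheme, open and closed in $Z^1(W_F,\hH)$.

Let $\cF$ be the category of free $W$-sets with finitely many orbits, that is, of finite sets over $BW$. It has finite coproducts, so it is sifted. For $\Omega\in\cF$, let $\hH_\Omega\cong\hH^{W\backslash\Omega}$ be the group of equivariant maps $\Omega\to\hH$. A cocycle $\varphi$ defines an $\hH_\Omega$-torsor
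\begin{equation}\label{eq:torsor}
\{e:\Omega\to\hH\mid e(w\omega)=\varphi(w)\,w(e(\omega))\}.
\end{equation}
This gives maps $Z^1(W,\hH)/\hH\to B\hH_\Omega$ which are natural in $\Omega$.

\begin{thm}[{\cite[Theorem VIII.5.1 and Proposition X.3.4]{FS}}]\label{thm:FS}
If $\pi_1(\hH)$ has no $\ell$-torsion, the symmetric monoidal functor
$\colim_{\Omega\in\cF}\Rep(\hH_\Omega)\to\Perf(Z^1(W,\hH)/\hH)$ is an equivalence.
\end{thm}

The left side is the sifted colimit approximation of \cite[Section X.3]{FS}. The theorem is proved there over $\Flb$ and over finite extensions of $\Z_\ell$. The cases $\Zlb$ and $\Qlb$ follow by passing to the limit and inverting $\ell$.

Now let $N$ be finitely generated and $S=\DD(N)$. Suppose that $W$ acts on the group $\tH=\hH\times S$, extending its action on $\hH$ and acting trivially on the quotient $S$. The factor $1\times S$ need not be stable. Then $\tH$ acts on $Z^1(W,\hH)$ by $(g\varphi)(w)=g\varphi(w)w(g)^{-1}$.

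Let $\tH_\Omega\cong\hH^{W\backslash\Omega}\times S$ be the group of pairs $(g,s)$, where $s\in S$ and $g:\Omega\to\tH$ is an equivariant map with constant image $s$ in $S$. Formula \eqref{eq:torsor}, applied to maps $e:\Omega\to\tH$ with constant image in $S$, defines an $\tH_\Omega$-torsor on $Z^1(W,\hH)$. It is $\tH$-equivariant by left multiplication, and it is natural in $\Omega$.

\begin{prop}\label{prop:twisted}
If $\pi_1(\hH)$ has no $\ell$-torsion, the symmetric monoidal functor
\[
\colim_{\Omega\in\cF}\Rep(\tH_\Omega)\longrightarrow\Perf(Z^1(W,\hH)/\tH)
\]
is an equivalence. The target is generated by $\Rep(\tH)$ under cones and retracts.
\end{prop}

\begin{proof}
Let $\Phi$ be the induced functor on Ind-categories. It is linear over $\IndPerf(BS)$. De-equivariantization commutes with colimits and takes $\IndPerf(B\tH_\Omega)$ to $\IndPerf(B\hH_\Omega)$, naturally in $\Omega$. So the composite of $\Phi^{\de}$ with
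\[
\IndPerf(Z^1(W,\hH)/\tH)^{\de}\longrightarrow\IndPerf(Z^1(W,\hH)/\hH)
\]
is the equivalence of Theorem \ref{thm:FS}. The displayed functor is fully faithful by Lemma \ref{lem:de}(2). Hence $\Phi^{\de}$ is an equivalence, and so is $\Phi$ by Lemma \ref{lem:de}(1). The last claim holds because every $\Omega$ maps to $W$, and $\tH_W=\tH$.
\end{proof}

\section{The twisted Hecke action}

Fix an embedding of $Z_G$ in an $F$-torus $T$. For Theorems \ref{thm:A} and \ref{thm:C} we will take $T=\mathbf T$. Put
\[
G'=(G\times T)/\{(z,z^{-1}):z\in Z_G\},\qquad D=T/Z_G,\qquad\Xi=X_*(D).
\]
There is a smooth surjection $\det:G'\to D$ with kernel $G$. Dually, $\hG'\to\hG$ is surjective with central kernel $\hD=\DD(\Xi)$. The center of $G'$ is $T$, so $\pi_1(\hG')=X^*(T)$ is torsion free.

\subsection{A tower over $\Bun_{G'}$}

The sheaf of $D$-bundles with a meromorphic trivialization away from $y$ is the constant sheaf $\Xi$. We write $\cO(\chi y)$ for the bundle attached to $\chi\in\Xi$. The stack $\Bun_D$ is a disjoint union of copies of $[*/D(F)]$ indexed by $B(D)=\Xi_\Gamma$. So the homomorphism of Picard stacks $\Xi\to\Bun_D$ is surjective. It is a torsor under its kernel $\cN$, a locally profinite abelian group which fits in an exact sequence
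\begin{equation}\label{eq:N}
0\to D(F)\to\cN\to\Xi\to\Xi_\Gamma\to0.
\end{equation}

For a family $\mathcal L$ of $D$-bundles, let $\Theta(\mathcal L)$ be the pullback of this torsor. It is the sheaf of trivializations of $\mathcal L$ away from $y$, and $\Theta(\mathcal L\otimes\mathcal L')$ is the sum of the torsors $\Theta(\mathcal L)$ and $\Theta(\mathcal L')$. For an open subgroup $K\subset\cN$, the quotient $N_K=\cN/K$ is finitely generated. We put $S_K=\DD(N_K)$ and $\Theta_K=\Theta/K$, and we define
\[
Y=\{(\cE,\theta):\cE\in\Bun_{G'},\ \theta\in\Theta(\det\cE)\},\qquad Y_K=Y/K.
\]
The map $f:Y_K\to\Bun_{G'}$ is an $N_K$-torsor, and $Y_{\cN}=\Bun_{G'}$.

We have $Y=\bigsqcup_{\chi\in\Xi}Y_\chi$, where $Y_\chi$ classifies $G'$-bundles with an isomorphism $\det\cE\cong\cO(\chi y)$. In particular $Y_0=\Bun_G$. Since $\pi_1(G')_\Gamma\to\Xi_\Gamma$ is surjective, each $Y_\chi$ contains a basic bundle. Twisting by it identifies $Y_\chi$ with $\Bun_{G_\chi}$ for an inner form $G_\chi$ of $G$.

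\begin{lem}\label{lem:tower}\leavevmode
\begin{enumerate}
\item The category $\cD(Y_K)$ is compactly generated. An object $B\in\Ds(Y_K)$ is lisse, resp.\ lisse and compact, if and only if $f_\natural B$ is.
\item Pullback gives an equivalence $\colim_K\cD(Y_K)^\omega\to\cD(Y)^\omega$, where $K$ runs over the open pro-$p$ subgroups of $D(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $f$ is separated and \'etale, $f^*$ and $f_\natural$ preserve lisse objects. Every $B$ is naturally a retract of $f^*f_\natural B=\bigoplus_{n\in N_K}n^*B$, which proves the claim on lisse objects. The functor $f_\natural$ preserves compact objects because $f^*$ preserves colimits. The converse holds because $\Hom(A,B)$ is naturally a retract of $\Hom(f_\natural A,f_\natural B)$.

For $b\in B(G')$, let $\widetilde{\mathcal M}_b\to\Bun_{G'}$ be the chart of \cite[Section V.3]{FS}. It classifies filtered bundles with trivialized associated graded, and it carries an action of $G'_b(F)$. Let $J\subset G'_b(F)$ be an open pro-$p$ subgroup. For lisse $B$, restriction identifies $R\Gamma(\widetilde{\mathcal M}_b/J,B)$ with the invariants $B_b^J$ in the stalk, and these functors are jointly conservative \cite[Propositions VII.7.2 and VII.7.4]{FS}.

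The determinant is constant on $\widetilde{\mathcal M}_b$, so a point $x\in Y(C)$ above $b$ gives a lift $\widetilde{\mathcal M}_b\to Y$. If $\det J\subset K$, this induces $g:\widetilde{\mathcal M}_b/J\to Y_K$. Put $A^K_{x,J}=g_\natural\Lambda$. Every lisse $B$ on $Y_K$ is a retract of a pullback from $\Bun_{G'}$, so
\[
\Hom(A^K_{x,J},B)=B_x^J.
\]
Hence the $A^K_{x,J}$ are compact generators.

(2) The transition maps are finite \'etale, so pullback along them preserves compact objects. The subgroup $\det J$ is open in $D(F)$, and the pullback of $A^K_{x,J}$ to level $\det J$ is a finite sum of objects $A_{x',J}^{\det J}$. So the colimit is generated by the objects $A=A^K_{x,J}$ with $K=\det J$.

The pullback of such an $A$ to $Y_{K'}$ is $A^{K'}_{x,J'}$, where $J'=J\cap\det^{-1}K'$. Its pullback to $Y$ is the compact generator of $\cD(\Bun_{G_\chi})$ attached to $x$ and $J_0=J\cap\ker\det$, because the charts for $G_\chi$ and $G'$ agree. The groups $J_0$ are cofinal, so these pullbacks generate $\cD(Y)$. Finally, $B_x$ is a complex of smooth representations, so
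\[
\colim_{K'}\Hom_{Y_{K'}}(A,B)=\colim_{K'}B_x^{J'}=B_x^{J_0}=\Hom_Y(A,B).\qedhere
\]
\end{proof}

\subsection{The twisted dual group}

Fix $K$, and take $P$ acting trivially on $\hG'$. Write $\Div^1=\Spd\,\widehat{\overline F}/W_F$, and let $\Sigma$ be the base change of $\Spd\,\widehat{\overline F}/P$ to $\Spd\,C$. It is a $W_F/P$-torsor over $\Div^1$, with a base point above $y$. For $\Omega\in\cF$, let $\Sigma_\Omega\cong\Sigma^{W\backslash\Omega}$ be the space of equivariant maps $\Omega\to\Sigma$.

\begin{lem}\label{lem:ff}
For every small $v$-stack $V$, the pullback $\pr^*:\Ds(V)\to\Ds(V\times\Sigma_\Omega)$ is fully faithful. In particular $\Sigma_\Omega$ is connected.
\end{lem}

\begin{proof}
By induction we may assume that $\Sigma_\Omega=\Sigma$. Pullback along base change from $\overline{\mathbb F}_q$ to $\Spd\,\widehat{\overline F}$ is fully faithful \cite[Proposition VII.2.6]{FS}. By descent, so is pullback along $V\times\Sigma\to V\times BP$. Pullback along $V\times BP\to V$ is fully faithful because $P$ is pro-$p$.
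\end{proof}

Let $\Xi_\Omega\cong\Xi^{W\backslash\Omega}$ be the character group of $\hD_\Omega$. Each $\chi\in\Xi_\Omega$ gives a section over $\Sigma_\Omega$ of the Beilinson--Drinfeld Grassmannian of $D$, namely the support of its Satake sheaf. This section defines a $D$-bundle $\cO(\chi)$, additively in $\chi$ and naturally in $\Omega$. We choose signs so that, for $\Omega=W$, its fiber at the base point is $\cO(\chi y)$.

We say that $P$ is \emph{adapted} to $K$ if the $N_K$-torsors $\Theta_K(\cO(\chi))$ on $\Sigma$ are trivial for all $\chi\in\Xi$. All sufficiently small $P$ are adapted. Indeed, $\cO(\chi)$ comes from a map $\Spd\,\widehat{\overline F}/P\to[*/D(F)]$, that is, from a continuous homomorphism $P\to D(F)$. It suffices that this homomorphism land in $K$ for $\chi$ in a basis of $\Xi$.

Assume that $P$ is adapted. The torsors $\Theta_K(\cO(\chi))$ are then trivial on every $\Sigma_\Omega$. Let $M_\Omega$ be the abelian group of pairs consisting of $\chi\in\Xi_\Omega$ and a section of $\Theta_K(\cO(\chi))$. Since $\Sigma_\Omega$ is connected, we obtain extensions
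\[
0\to N_K\to M_\Omega\to\Xi_\Omega\to0,\qquad m\mapsto\bar m,
\]
which are functorial in $\Omega$. The group $M=M_W$ does not depend on $P$. It carries an action of $W_F$, which is trivial on $N_K$ and is the usual one on $\Xi$. The tautological trivialization of $\cO(\chi y)$ at the base point gives an additive splitting $\sigma:\Xi\to M$, which is not equivariant in general. We define
\[
\tG_K=(\hG'\times\DD(M))/\hD,\qquad\cX_K=Z^1(W_F,\hG')/\tG_K.
\]
The splitting $\sigma$ identifies $\tG_K$ with $\hG'\times S_K$, and the action of $W_F$ becomes
\[
w(g,s)=(c_s(w)\,w(g),s)
\]
for a homomorphism $c:S_K\to Z^1(W_F,\hD)$. So Proposition \ref{prop:twisted} applies to $\tG_K$.

If $\Omega=W\times I$, the natural map $M^I\to M_\Omega$ identifies $M_\Omega$ with the pushout of $M^I$ along the sum $N_K^I\to N_K$, since both are extensions of $\Xi^I$ by $N_K$. It follows that
\begin{equation}\label{eq:rep}
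\Rep(\tG_{K,\Omega})=\bigoplus_{m\in M_\Omega}\Rep(\hG'_\Omega)_{\bar m}
\end{equation}
as symmetric monoidal categories, naturally in $\Omega$. Here the subscript $\bar m$ denotes the summand on which $\hD_\Omega$ acts by $\bar m$.

\subsection{Twisted Hecke stacks}

Let $\Hck_\Omega\rightrightarrows\Bun_{G'}\times\Sigma_\Omega$ be the groupoid of modifications $\cE\dashrightarrow\cE'$ at the legs given by $\Sigma_\Omega$. A map $\Omega\to\Omega'$ induces a map of groupoids $\Hck_\Omega\times_{\Sigma_\Omega}\Sigma_{\Omega'}\to\Hck_{\Omega'}$. The construction of \cite[Section IX.2]{FS}, pulled back to $\Sigma_\Omega$, gives monoidal functors
\[
\Rep(\hG'_\Omega)\to\Ds(\Hck_\Omega),\qquad V\mapsto\mathcal S'_V,
\]
which are natural in $\Omega$. The kernel $\mathcal S'_V$ is the solid dual of the Verdier dual of the Satake sheaf. We write $T_V$ for the corresponding operator.

For $\chi\in\Xi_\Omega$, let $i:\Hck_\Omega^\chi\to\Hck_\Omega$ be the closed substack on which the induced modification of $D$-bundles is given by $\chi$. On it we have $\det\cE'=\det\cE\otimes\cO(\chi)$. Define
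\[
\widetilde\Hck_\Omega=\bigsqcup_{m\in M_\Omega}\Hck_\Omega^{\bar m}.
\]
This is a groupoid on $\Bun_{G'}\times\Sigma_\Omega$, in which composition adds the labels $m$. It acts on $Y_K\times\Sigma_\Omega$ by the rule
\begin{equation}\label{eq:action}
(m,\ \cE\dashrightarrow\cE')\cdot(\cE,\theta)=(\cE',\theta+m).
\end{equation}
The groupoid and its action are functorial in $\Omega$, because $M_\Omega$ is.

\begin{lem}\label{lem:hecke}
The category $\Rep(\tG_{K,\Omega})$ acts on $\Ds(Y_K\times\Sigma_\Omega)$, naturally in $\Omega$. The operator $T_{V,m}$ attached to an object $V$ in the $m$-th summand of \eqref{eq:rep} satisfies $f_\natural T_{V,m}=T_Vf_\natural$.
\end{lem}

\begin{proof}
If $V$ has weight $\chi$, its Satake sheaf is supported on $\Hck_\Omega^\chi$. The solid dual takes proper pushforward to $\natural$-pushforward \cite[Proposition VII.4.3]{FS}, so $\mathcal S'_V$ lies in the image of $i_\natural$. This functor is fully faithful because $i$ is a monomorphism.

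Thus $m\mapsto\Ds(\Hck_\Omega^{\bar m})$ is a full monoidal subcategory of the constant $M_\Omega$-graded monoidal category $m\mapsto\Ds(\Hck_\Omega)$, and it is preserved by the transition functors in $\Omega$. The graded monoidal functor given by $\mathcal S'$ on the summands of \eqref{eq:rep} takes values in this subcategory. We obtain monoidal functors $\Rep(\tG_{K,\Omega})\to\Ds(\widetilde\Hck_\Omega)$, natural in $\Omega$.

Now apply Section \ref{sec:sheaves} to the action \eqref{eq:action}. The last formula holds because $f$ is $\widetilde\Hck_\Omega$-equivariant.
\end{proof}

\subsection{The action at finite level}

For $K'\subset K$ we have a projection $\pi:Y_{K'}\to Y_K$. We also have an inclusion $\tG_K\subset\tG_{K'}$, which makes $\cX_K\to\cX_{K'}$ a $\DD(K/K')$-torsor.

\begin{thm}\label{thm:level}
For every open subgroup $K\subset\cN$ there is a compactly supported action of $\Perf(\cX_K)$ on $\cD(Y_K)^\omega$ which induces the operators $T_{V,m}$. In particular, the characters of $S_K$ act by deck transformations. For $K=\cN$ it is the Fargues--Scholze action for $G'$. For $K'\subset K$, the functor $\pi_\natural$ is $\Perf(\cX_{K'})$-linear, and so is $\pi^*$ if $K/K'$ is finite.
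\end{thm}

\begin{proof}
Let $P$ be adapted to $K$. Let $\cD_{K,P}\subset\cD(Y_K)^\omega$ be the thick subcategory of objects $A$ such that
\[
T_{V,m}(\pr^*A)\in\pr^*\cD(Y_K)^\omega\qquad\text{for all }\Omega,\ V,\ m.
\]

\emph{Every compact $A$ lies in $\cD_{K,P}$ for small $P$.} The object $f_\natural A$ is compact. By \cite[Theorem IX.2.2 and Proposition IX.5.1]{FS}, all its Hecke translates are compact, and there is a $P$ which acts trivially on each leg of each of them. So for $B=T_{V,m}(\pr^*A)$ we have $f_\natural B=\pr^*A'$ with $A'$ lisse and compact. As $B$ is a retract of $f^*f_\natural B$, Lemma \ref{lem:ff} gives $B=\pr^*B_0$. Then $f_\natural B_0=A'$, so $B_0$ is lisse and compact by Lemma \ref{lem:tower}(1).

\emph{The category $\cD_{K,P}$ is stable.} Let $A\in\cD_{K,P}$ and $T_{V,m}(\pr^*A)=\pr^*B_0$, and let $(V',m')$ be defined over $\Omega'$. The pullback of $T_{V',m'}(\pr^*B_0)$ to $\Sigma_{\Omega\sqcup\Omega'}$ is $T_{V\boxtimes V',m+m'}(\pr^*A)$, which lies in $\pr^*\cD(Y_K)^\omega$. Restricting along a section of $\Sigma_{\Omega\sqcup\Omega'}\to\Sigma_{\Omega'}$ shows that $B_0\in\cD_{K,P}$.

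\emph{Construction of the action.} By Lemma \ref{lem:hecke}, the rule
\[
\Omega\longmapsto\big(\Rep(\tG_{K,\Omega}),\ \pr^*\cD_{K,P}\big)
\]
is a functor from $\cF$ to pairs consisting of a monoidal category and a module over it. By Lemma \ref{lem:ff}, its second component is the constant functor with value $\cD_{K,P}$. Sifted colimits of such pairs are computed on the underlying categories. Hence $\colim_\Omega\Rep(\tG_{K,\Omega})$ acts on $\cD_{K,P}$. By Proposition \ref{prop:twisted}, this colimit is $\Perf(Z^1(W_F/P,\hG')/\tG_K)$.

\emph{Change of level.} If $P'\subset P$, the groupoid and its action for $P'$ are pulled back from those for $P$. So $\cD_{K,P}\subset\cD_{K,P'}$ is linear with respect to restriction of perfect complexes. Taking the union over $P$ gives the required action. For $K=\cN$ this is the construction of \cite[Chapter X]{FS}.

If $K'\subset K$, the map $\pi$ is equivariant for the groupoid of level $K'$, which acts on $Y_K$ through the surjection between the groups $M_\Omega$. So $\pi_\natural$ and $\pi^*$ are linear over $\Rep(\tG_{K',\Omega})$, naturally in $\Omega$ and $P$. They preserve compact objects in the stated cases, and the linearity passes to the colimit over $\Omega$.
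\end{proof}

\subsection{Dependence on choices}\label{sec:choices}

The action of Theorem \ref{thm:level} recovers the equivariance of the operators under the whole Weil group, and it does not depend on $W^0$. The reason is the same as in the untwisted case.

Choose an open procyclic subgroup $I'\subset I_F/P$ of pro-order prime to $p$, which is normal in $W_F/P$ and acts trivially on $\tG_K$. Then $I'\cap W\cong\Z[1/p]$, and $W$ surjects onto the discrete group $(W_F/P)/I'$. The operators $T_{V,m}$ are defined over powers of $\Sigma/I'$. So they are continuously $I'$-equivariant in each leg, compatibly with the action of $(W_F/P)/I'$. The same holds for the operators induced by any action of $\Perf(Z^1(W_F/P,\hG')/\tG_K)$.

Morphism complexes between compact objects are relatively discrete over $\Z_\ell$ \cite[Proposition IX.1.2]{FS}. On such a complex, continuous $I'$-cohomology is the fiber of $\tau-1$ for any topological generator $\tau$. Since $I'\cap W$ is an increasing union of cyclic groups generated by such elements, it has the same cohomology. Thus restriction from continuous $I'$-equivariance to $(I'\cap W)$-equivariance is fully faithful. Our action is therefore the unique one inducing the continuously equivariant operators $T_{V,m}$, and this characterization does not mention $W^0$.

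\section{Extended spectral action}

\subsection{Passage to the limit}

Put $\cY=Z^1(W_F,\hG)/\hG'$. It is a $\hD$-gerbe over $\Par_G$. So $\Perf(\cY)$ is $\Xi$-graded, and its degree zero part is $\Perf(\Par_G)$.

\begin{prop}\label{prop:Y}
There is a compactly supported action of $\Perf(\cY)$ on $\cD(Y)^\omega$ with the following properties.
\begin{enumerate}
\item Objects of degree $\chi$ send $\cD(Y_{\chi'})$ to $\cD(Y_{\chi'+\chi})$.
\item $\Rep(\hG')$ acts by the Satake kernels on the groupoid of modifications at $y$ which respect $\theta$.
\item On $Y_\chi\cong\Bun_{G_\chi}$, the action of $\Perf(\Par_G)$ induces the Hecke action of \cite{FS}.
\end{enumerate}
\end{prop}

\begin{proof}
The group $S_K$ acts on $Z^1(W_F,\hG')$ through multiplication by $\hD$-valued cocycles. So reduction modulo $\hD$ and the projection $\tG_K\to\hG'$ define maps $\cX_K\to\cY$, compatibly in $K$. By Theorem \ref{thm:level}, $\Perf(\cY)$ acts on each $\cD(Y_K)^\omega$, and the pullback functors are linear. By Lemma \ref{lem:tower}(2), it acts on $\cD(Y)^\omega$. The action is compactly supported because every compact object comes from some $\cD_{K,P}$.

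(1) Let $K\subset D(F)$. A section of $\Theta_K(\mathcal L)$ has a locally constant order at $y$, with values in $\Xi$. This gives a $W_F$-invariant homomorphism $\deg:M\to\Xi$ with $\deg\circ\,\sigma=\mathrm{id}$. By \eqref{eq:action}, the operator $T_{V,m}$ shifts the pieces $Y_{\chi'}/K$ by $\deg m$.

Dually, $\deg$ gives a central homomorphism $\hD\to\tG_K$ with $W_F$-invariant image, lifting $\hD\subset\hG'$. Its image acts trivially on $Z^1(W_F,\hG')$, so it defines a grading of $\Perf(\cX_K)$ compatible with that of $\Perf(\cY)$. By Proposition \ref{prop:twisted}, the part of degree $\chi$ is generated on each component by the $(V,m)$ with $\deg m=\chi$. This proves (1).

(2) A representation $V$ of $\hG'$ of weight $\chi$ acts by $T_{V,\sigma(\chi)}$. We may compute this operator at the base point of $\Sigma$. There $\theta+\sigma(\chi)$ is the transport of $\theta$ along the modification.

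(3) Representations of $\hG_\Omega$ form the summand $m=0$ of \eqref{eq:rep}. They act through $\Hck_\Omega^0$, whose action lifts to $Y$. Its pullback to $Y_\chi$ is the Hecke stack of $G_\chi$, and the kernels agree by the functoriality of geometric Satake for $G_\chi\subset G'_\chi$, as in the proof of \cite[Theorem IX.6.1]{FS}. So the Hecke action on $\cD(Y_\chi)^\omega$ is the colimit of the actions at finite level. By Section \ref{sec:choices}, this identification is equivariant for the Weil group.
\end{proof}

\subsection{From $Y$ to $\Bun_G^e$}

We recall the geometry from \cite[Sections 2.1 and 2.4]{DE}. There is an exact sequence of pro-multiplicative groups $1\to u\to\tilde t\to t\to1$. For a torus $T$, one has $\Hom_F(t,T)=X_*(T)$ and $\Hom_F(\tilde t,T)=X_*(T)_\Q$. The Kaletha gerbe is $\mathfrak X=[\mathcal T/\tilde t]$, where $\mathcal T$ is a $t$-torsor on the Fargues--Fontaine curve. Over $\Spd\,C$, the torsor $\mathcal T$ has a trivialization away from $y$, and its pushout along $\nu\in X_*(T)$ is $\cO(\nu y)$ as a bundle trivialized away from $y$. The last statement holds up to a universal sign, which we absorb into the identification of $\Hom_F(\tilde t,T)$.

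Let $L\subset X_*(T)_\Q$ be the group of $\nu$ whose image $\bar\nu\in X_*(D)_\Q$ lies in $\Xi$. The map $L\to\Xi$ is surjective. Pushing out the $\tilde t$-torsor $\mathcal T\to\mathfrak X$ along $\nu\in L$ gives a $T$-torsor $\mathcal Q'_\nu$ on $\mathfrak X$, multiplicatively in $\nu$. Its pushout to $D$ is the pullback of $\cO(\bar\nu y)$. So $u$ acts on $\mathcal Q'_\nu$ through a homomorphism to $Z_G$, which we denote by $\lambda_\nu^{-1}$. The map $\nu\mapsto\lambda_\nu$ induces an isomorphism $L/X_*(T)\cong\Hom_F(u,Z_G)$. Put
\[
Y_L=\bigsqcup_{\nu\in L}Y_{\bar\nu},\qquad\hG^L=(\hG'\times\DD(L))/\hD.
\]

\begin{lem}\label{lem:dictionary}\leavevmode
\begin{enumerate}
\item There are isomorphisms $Y_{\bar\nu}\cong\Bun_G^{e,\lambda_\nu}$ which make $Y_L\to\Bun_G^e$ an $X_*(T)$-torsor. Here $\nu\in X_*(T)$ acts by twisting by $\cO(\nu y)$ and translating the index in $L$.
\item There is an exact sequence $1\to\hG^e\to\hG^L\to\widehat T\to1$, compatible with the maps to $\hG$, and $\DD(L)$ surjects onto $\widehat T$.
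\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $G\times T=G'\times_DT$, and $G'\to D$ is smooth and surjective. So the rule $\mathcal P\mapsto\cE=(\mathcal P\times\mathcal Q'_\nu)\times^{G\times T}G'$ is an equivalence from $G$-torsors on $\mathfrak X$ to $G'$-torsors on $\mathfrak X$ with determinant $\cO(\bar\nu y)$. The band acts trivially on $\cE$ exactly when it acts on $\mathcal P$ through $\lambda_\nu$. In that case $\cE$ descends uniquely to the curve \cite[Lemma 3.4.1]{DE}. The statement about twisting follows from the multiplicativity of $\mathcal Q'_\nu$.

(2) Let $T_G\subset G$ and $T'=(T_G\times T)/Z_G\subset G'$ be maximal tori. The weight lattice $L_G$ of $\hG^e$ consists of the $\mu\in X_*(T_G)_\Q$ which are integral on the roots. Both $L_G/X_*(T_G)$ and $L/X_*(T)$ are identified with $\Hom(\mu_\infty,Z_G)$, where $\mu_\infty=\varprojlim\mu_n$. A pair $(\mu,\nu)$ of rational cocharacters has integral image in $X_*(T')_\Q$ exactly when the induced map $\mu_\infty\to T_G\times T$ lands in the antidiagonal $Z_G$. Hence the weight lattice of $\hG^L$ is
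\[
X_*(T')\times_\Xi L=\{(\mu,\nu)\in L_G\times L:[\mu]=-[\nu]\}.
\]
The pairs $(0,\nu)$ form the group $X_*(T)$. They are characters of $\hG^L$, the quotient by them is $L_G$, and they inject into $L$. The pairs $(\mu,0)$ are the weights of $\hG$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:Y}(1), we obtain an action of
\[
\Perf(Z^1(W_F,\hG)/\hG^L)=\bigoplus_{\nu\in L}\Perf(\cY)_{\bar\nu}\qquad\text{on}\qquad\cD(Y_L)^\omega=\bigoplus_{\nu\in L}\cD(Y_{\bar\nu})^\omega.
\]
The Satake sheaf of a character $\nu\in X_*(T)$ is the constant sheaf on the central modification by $\cO(\nu y)$. By Proposition \ref{prop:Y}(2), $\Rep(\widehat T)$ therefore acts through the deck transformations of $Y_L\to\Bun_G^e$.

Now de-equivariantize both categories with respect to $\widehat T$. In each of them, $X_*(T)$ freely permutes the summands indexed by $L$. By Lemma \ref{lem:dictionary}, the module becomes $\cD(\Bun_G^e)$. The monoidal category becomes $\IndPerf(\Par_G^e)$, because restriction to $\hG^e$ identifies the summand of degree $\nu$ with the summand of degree $-[\nu]$. This is the required action.

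Property (1) follows from parts (1) and (3) of Proposition \ref{prop:Y}. For good $\ell$, an action inducing the Hecke action is unique by \cite[Theorem X.0.1]{FS}.

For property (2), take $T=\mathbf T$. Then $\mathcal Q'_\nu$ is the torsor of \cite[Definition 3.2.3]{DE}, and away from $y$ it reduces to a $Z_G$-torsor $\mathcal Q_\nu$. Suppose that $(\cE_i,\theta_i)\in Y_{\bar\nu_i}$ corresponds to $\mathcal P_i$, for $i=0,1$. The reduction of $\cE_i$ to $G$ defined by $\theta_i$ is $\mathcal Q_{\nu_i}\cdot\mathcal P_i$. So a modification respecting $\theta$ is an isomorphism $\mathcal Q_{\nu_0-\nu_1}\cdot\mathcal P_0\cong\mathcal P_1$ away from $y$.

Dividing by $X_*(T)$ and choosing representatives for $L/X_*(T)$ gives the extended Hecke stack of \cite[Definition 3.2.7]{DE}. Composition has to be corrected by the $2$-cocycle of the representatives, using the trivialization of $\mathcal T$, and this is the convolution of \cite[Section 3.3]{DE}. Our kernels are pulled back from the local Hecke stack of $G'$, and those of \cite{DE} from that of $G/Z$ with $Z$ finite. Geometric Satake is compatible with the maps from these groups to $G_{\mathrm{ad}}$. So on each component, both kernels are the pullback of the Satake sheaf of $V|_{\hG_{\mathrm{sc}}}$, compatibly with convolution. This proves (2).

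Finally, $\mathbf T$ is canonical, and the action does not depend on $W^0$ by Section \ref{sec:choices}.
\end{proof}

\begin{rque}
In \cite[Theorem 4.2.3]{DE}, the actions of $\Perf(\Par_G)$ and $\Rep(\hG^e)$ are combined through a relative tensor product. As the category of endofunctors is not symmetric monoidal, this step needs a commutation constraint between the two actions. Our construction supplies one, and we do not use that theorem.
\end{rque}

\section{Around the reduction conjecture}

\subsection{Proof of Theorem \ref{thm:B}}

Let $\mathsf A$ be the character group of $\ker(\hG^e\to\hG)$. It is isomorphic to $\Hom_F(u,Z_G)=\Hom(\pi_1(\hG),\Q/\Z)$. The categories $\Rep(\hG^e)$ and $\Perf(\Par_G^e)$ are $\mathsf A$-graded. We index the pieces of $\Bun_G^e$ by $\mathsf A$ in such a way that objects of degree $a$ shift the index by $a$. This is possible for our action by construction, and for the operators of \cite{DE} by their Lemma 4.4.1. The proof below uses nothing else about the action.

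\begin{lem}\label{lem:dade}
Let $\cR=\bigoplus_{a\in\mathsf A}\cR_a$ be a compactly generated rigid symmetric monoidal graded category, and let $\mathcal M=\bigoplus_a\mathcal M_a$ be a compactly generated graded module over it. Then $\cR\otimes_{\cR_0}\mathcal M_0\to\mathcal M$ is fully faithful. Its image contains $\mathcal M_a$ if $\cR_a$ contains a dualizable object of invertible dimension.
\end{lem}

\begin{proof}
The source is generated by the compact objects $V\boxtimes B$, with $V$ homogeneous and compact and $B\in\mathcal M_0^\omega$. Their images $V*B$ are compact. The source is graded, with degree zero part $\mathcal M_0$. By duality, both $\Hom(V\boxtimes B,V'\boxtimes B')$ and $\Hom(V*B,V'*B')$ are identified with
\[
\Hom_{\mathcal M_0}\big(B,(V^\vee\otimes V')_0*B'\big).
\]
This proves full faithfulness. If $V\in\cR_a$ has invertible dimension, the unit is a retract of $V\otimes V^\vee$. So any $B\in\mathcal M_a$ is a retract of $V*(V^\vee*B)$, and $V^\vee*B$ lies in $\mathcal M_0$.
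\end{proof}

\begin{lem}\label{lem:weyl}
If $a\in\bigcap_k\ell^k\mathsf A$, then $\hG^e$ has a representation of degree $a$ on a free $\Lambda$-module of rank congruent to $1$ modulo $\ell$.
\end{lem}

\begin{proof}
Let $\rho$ be the half-sum of the positive coroots of $G$. Choose $k\geq1$ such that $\ell^k$ divides none of the heights $\langle\alpha,\rho\rangle$ of the positive roots $\alpha$. Write $a=\ell^ka'$, and choose a dominant weight $\mu$ of $\hG^e$ of degree $a'$. The Weyl module of highest weight $\ell^k\mu$ has degree $a$, and its rank is
\[
\prod_{\alpha>0}\Big(1+\ell^k\frac{\langle\alpha,\mu\rangle}{\langle\alpha,\rho\rangle}\Big).
\]
Every factor lies in $1+\ell\Z_{(\ell)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $\pi_1(\hG)$ has no $\ell$-torsion, then $\mathsf A$ is $\ell$-divisible. By Lemma \ref{lem:weyl}, every degree then contains a representation of invertible rank. If $\Lambda=\Qlb$, any nonzero representation has invertible rank. Now apply Lemma \ref{lem:dade} to $\mathcal M=\cD(\Bun_G^e)$. We take for $\cR$ either $\IndPerf(B\hG^e)$ or, one component at a time, $\IndPerf(\Par_G^e)$. This gives both equivalences.

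The same lemma applies to $\mathcal M=\IndCoh_{\nilp}(\Par_G^e)$, whose degree zero part is $\IndCoh_{\nilp}(\Par_G)$. So extension of scalars turns $(\mathrm C_G)$ into $(\mathrm C^e_G)$. Conversely, an equivalence as in $(\mathrm C_G^e)$ is given on compact objects by the right adjoint of the graded functor $\mathcal G\mapsto\mathcal G*\cW$ on $\IndPerf(\Par_G^e)$. Hence it preserves degrees, and its degree zero part gives $(\mathrm C_G)$.
\end{proof}

\begin{rque}
For arbitrary $\ell$, the proof shows that \eqref{eq:red} is fully faithful. Its image contains the pieces indexed by $\bigcap_k\ell^k\mathsf A$, and in particular those indexed by elements of order prime to $\ell$. The argument gives nothing further for $G=\mathrm{SL}_2$ and $\Lambda=\overline{\mathbb F}_2$, where every representation of nonzero degree has even rank.
\end{rque}

\subsection{Reduction to connected center}

In this subsection we assume that $D$ is an induced torus. This holds for $T=\mathbf T$, because the simple roots form a $\Gamma$-stable basis of $X^*(\mathbf T/Z_G)$. We use the actions constructed from $T$, and we prove the following form of Theorem \ref{thm:C}.

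\begin{thm}\label{thm:Cgen}
If $D$ is induced, then $(\mathrm C_{G'})$ implies $(\mathrm C_G)$ and $(\mathrm C_G^e)$.
\end{thm}

\begin{lem}\label{lem:cft}
Let $K\subset D(F)$ be an open pro-$p$ subgroup. Then $\cX_K\to\cY$ is a torsor under the discrete group $K^\vee$ of smooth characters of $K$.
\end{lem}

\begin{proof}
Put $S_\infty=\colim_KS_K$, so that $S_\infty/S_K=K^\vee$. It suffices to show that $c:S_\infty\to Z^1(W_F,\hD)$ is an isomorphism, and that $Z^1(W_F,\hG')\to Z^1(W_F,\hG)$ is a torsor under this group.

For the first claim we may assume that $D=\mathrm{Res}_{E/F}\mathbb G_m$. Let $R$ be a $\Lambda$-algebra. Since $\Xi_\Gamma$ is free, \eqref{eq:N} exhibits $S_\infty(R)$ as an extension of the group of smooth characters $E^\times\to R^\times$ by $\hD(R)/\hD^\Gamma(R)$. The invariance of $\deg$ shows that $c$ maps this subgroup isomorphically onto the coboundaries.

By Shapiro's lemma, $H^1(W_F,\hD(R))$ is the group of continuous characters $W_E\to R^\times$. On the quotients, $c$ is given up to sign by composition with the monodromy $W_E\to E^\times$ of the map $\Div^1_E\to[*/E^\times]$, $x\mapsto\cO(x)$. This map classifies the Lubin--Tate torsor \cite[Section II.2.1]{FS}, so its monodromy is the reciprocity map, up to sign. The first claim now follows from local class field theory, since $E^\times$ has an open pro-$p$ subgroup.

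For the second claim, the map is clearly a pseudo-torsor, so we need it to be flat and surjective. We may check this over $\Z_\ell$. The derived enhancements of the three schemes of cocycles are classical and flat over $\Z_\ell$; see \cite[Sections VIII.1 and VIII.2]{FS} and \cite[Section 3.1]{Zhu}. So each nonempty derived geometric fiber is a base change of $Z^1(W_F,\hD)$, and it is classical. The local criterion gives flatness.

The image is therefore open, and it remains to lift points with values in $k=\Flb$ or $\Qlb$. Over $\Qlb$ we pass to Weil--Deligne parameters, whose monodromy operator lifts uniquely. In both cases the obstruction lies in $H^2(W_F,\hD(k))$, with discrete coefficients. This group vanishes by Shapiro's lemma and Tate's theorem that $H^2(\Gamma_E,\Q/\Z)=0$ \cite[Section 6]{Ser}.
\end{proof}

\begin{lem}\label{lem:basechange}
For open subgroups $K'\subset K$ of $\cN$, the functor $\pi_\natural$ induces an equivalence
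\[
\cD(Y_{K'})\otimes_{\IndPerf(\cX_{K'})}\IndPerf(\cX_K)\cong\cD(Y_K).
\]
\end{lem}

\begin{proof}
We de-equivariantize with respect to $\DD(K/K')$. By Lemma \ref{lem:de}(2) and the generation statement in Proposition \ref{prop:twisted}, we have $\IndPerf(\cX_{K'})^{\de}=\IndPerf(\cX_K)$. So the left side is $\cD(Y_{K'})^{\de}$. The group $K/K'$ acts by deck transformations, and $\pi^*\pi_\natural B=\bigoplus_{n\in K/K'}n^*B$. Comparing with \eqref{eq:de} gives full faithfulness. The image generates because $\pi^*$ is conservative.
\end{proof}

For an open and closed substack $\cU$ of a stack of parameters, we write $e_{\cU}$ for the corresponding idempotent. Let $\cW_K\in\cD(Y_K)$ be the extension by zero of the compact induction of $\psi$ from $U(F)$ to $\det^{-1}(K)\subset G'(F)$. Then $\pi_\natural\cW_{K'}=\cW_K$, and $\cW_\cN$ is the Whittaker sheaf of $G'$.

\begin{lem}\label{lem:sheet}
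Let $\cY_0$ be a connected component of $\cY$. For small $K$ there is an open and closed substack $\cU\subset\cX_K$ which maps isomorphically to $\cY_0$. Pullback gives a $\Perf(\cY_0)$-linear equivalence $e_\cU\cD(Y_K)\cong e_{\cY_0}\cD(Y)$ which sends $e_\cU\cW_K$ to $e_{\cY_0}\cW$.
\end{lem}

\begin{proof}
Start with any open pro-$p$ subgroup $K_0\subset\det G'(F)$. A connected component of $\cX_{K_0}$ above $\cY_0$ is quasi-compact. By Lemma \ref{lem:cft}, it is a torsor over $\cY_0$ under a finite subgroup of $K_0^\vee$. Take $K\subset K_0$ in the kernel of these finitely many characters, and let $\cU$ be the image of the component in $\cX_K$.

For $K'\subset K$, the image $\cU'\subset\cX_{K'}$ of $\cU$ also maps isomorphically to $\cY_0$. The other components above $\cY_0$ are the translates of $\cU'$ by $K'^\vee$. Each translate is identified with $\cU'$ at some deeper level.

By Lemma \ref{lem:basechange}, the functor $e_\cU\pi_\natural:e_{\cU'}\cD(Y_{K'})\to e_\cU\cD(Y_K)$ is an equivalence. Its inverse is its right adjoint $\pi^*$. Lemma \ref{lem:tower}(2) and the previous paragraph now give
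\[
e_{\cY_0}\cD(Y)=\colim_{K'}e_{\cU'}\cD(Y_{K'})=e_\cU\cD(Y_K).
\]

Since $\pi$ is finite \'etale, we have $\pi_\natural=\pi_*$. The counit $\pi^*\cW_K=\pi^*\pi_*\cW_{K'}\to\cW_{K'}$ is restriction of functions from $\det^{-1}(K)$ to $\det^{-1}(K')$. These functions are locally constant with compact support modulo $U(F)$. So $\cW$ is the colimit of the pullbacks of the $\cW_{K'}$ to $Y$. As above, $e_{\cY_0}\cW$ is then the colimit of the pullbacks of the $e_{\cU'}\cW_{K'}$. The maps $\pi^*e_\cU\cW_K\to e_{\cU'}\cW_{K'}$ are counits of an equivalence, so they are isomorphisms.
\end{proof}

Let $r:\widetilde\cU\to\cU$ be the restriction of the $S_K$-torsor $\Par_{G'}\to\cX_K$. As in \cite[Conjecture X.3.5]{FS}, we view $\Coh$ as a full subcategory of $\IndPerf$ through the restricted Yoneda functor $\iota:\mathrm{QCoh}\to\IndPerf$.

\begin{lem}\label{lem:coh}
An object $\mathcal G\in\IndPerf(\cU)$ lies in $\Coh_{\nilp}(\cU)$ if and only if $r^*\mathcal G$ lies in $\Coh_{\nilp}(\widetilde\cU)$.
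\end{lem}

\begin{proof}
Let $\Psi$ be the left adjoint of $\iota$. An object $\mathcal G$ is coherent exactly when $\Psi\mathcal G$ is coherent and $\mathcal G\to\iota\Psi\mathcal G$ is an isomorphism. The functor $r^*$ is conservative and commutes with $\Psi$. It also commutes with $\iota$ on coherent complexes, by the proof of Lemma \ref{lem:de}(2) and because pullbacks generate $\IndPerf(\widetilde\cU)$. So coherence descends along the faithfully flat map $r$.

Recall from \cite[Section VIII.2.2]{FS} that the singular support of $\mathcal G$ is computed on affine charts. It is the support of $\mathrm{Ext}^*(\mathcal G,\mathcal G)$ as a module over $\mathrm{Sym}\,H^1(\mathbb T)$, where $\mathbb T$ is the tangent complex. The map $r$ is syntomic, so $H^1(\mathbb T_{\widetilde\cU})\to r^*H^1(\mathbb T_\cU)$ is surjective. Moreover $\mathrm{Ext}^*(r^*\mathcal G,r^*\mathcal G)=r^*\mathrm{Ext}^*(\mathcal G,\mathcal G)$, with the action factoring through this surjection; compare \cite[Section 7]{AG}.

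So the singular support of $r^*\mathcal G$ is the pullback of that of $\mathcal G$. At each parameter it is embedded by the map $H^0(W_F,\widehat{\mathfrak g}^*(1))\to H^0(W_F,\widehat{\mathfrak g}'^*(1))$. The inclusion $\widehat{\mathfrak g}^*\subset\widehat{\mathfrak g}'^*$ is closed and equivariant. Hence it preserves and reflects nilpotence, which is the condition that the orbit closure contain $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Cgen}]
Assume $(\mathrm C_{G'})$. Fix $\cY_0$, and choose $K$ and $\cU$ as in Lemma \ref{lem:sheet}. The object $f_\natural e_\cU\cW_K=e_{\widetilde\cU}\cW_\cN$ corresponds to $\cO_{\widetilde\cU}$, so it is compact. By Lemma \ref{lem:tower}(1), $e_\cU\cW_K$ is compact. Hence the functor
\[
\IndPerf(\cU)\to e_\cU\cD(Y_K),\qquad\mathcal G\mapsto\mathcal G*e_\cU\cW_K,
\]
has a right adjoint $\Phi$ which preserves colimits and is $\IndPerf(\cU)$-linear.

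By Lemma \ref{lem:basechange}, de-equivariantization with respect to $S_K$ takes this adjoint pair to the corresponding pair for $G'$ over $\widetilde\cU$. On compact objects, the right adjoint $\Phi'$ for $G'$ is the equivalence of $(\mathrm C_{G'})$. So for compact $B$, the object $r^*\Phi(B)=\Phi'(f_\natural B)$ lies in $\Coh_{\nilp}(\widetilde\cU)$. By Lemma \ref{lem:coh}, $\Phi(B)$ lies in $\Coh_{\nilp}(\cU)$. Ind-extension from compact objects gives a linear functor
\[
\mathbb L:e_\cU\cD(Y_K)\longrightarrow\IndCoh_{\nilp}(\cU).
\]

The composite of $\mathbb L^{\de}$ with $\IndCoh_{\nilp}(\cU)^{\de}\to\IndCoh_{\nilp}(\widetilde\cU)$ is the equivalence for $G'$. The second functor is fully faithful by Lemma \ref{lem:de}(2). So $\mathbb L^{\de}$ is an equivalence, and so is $\mathbb L$ by Lemma \ref{lem:de}(1). The unit map $\cO\to\mathbb L(e_\cU\cW_K)$ is an isomorphism, because it becomes one after applying $r^*$.

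We now use Lemma \ref{lem:sheet} and let $\cY_0$ vary. This gives a $\Perf(\cY)$-linear equivalence $\cD(Y)\cong\IndCoh_{\nilp}(\cY)$ sending $\cW$ to $\cO$. On compact objects it is the right adjoint of the graded functor $\mathcal G\mapsto\mathcal G*\cW$, so it preserves the $\Xi$-gradings. Its degree zero part is $(\mathrm C_G)$. Regrading along $L\to\Xi$ and de-equivariantizing with respect to $\widehat T$, as in the proof of Theorem \ref{thm:A}, gives $(\mathrm C_G^e)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SL}]
For $G=\mathrm{SL}_n$ take $T=\mathbb G_m$, so that $G'=\mathrm{GL}_n$ and $D=\mathbb G_m$. Theorem \ref{thm:Cgen} and \cite[Theorem 1.1.1]{HM} give $(\mathrm C_{\mathrm{SL}_n})$. Since $\Lambda=\Qlb$, the action in this statement is that of Fargues and Scholze. Theorem \ref{thm:B} then gives $(\mathrm C^e_{\mathrm{SL}_n})$.
\end{proof}

\end{document}
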